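\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\nb}{\overline\nabla}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Embedded constant mean curvature annuli]{Properly embedded constant mean curvature annuli in $\H^2\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the properly embedded annuli with constant mean curvature $H>\frac12$ in $\H^2\times\R$. For each $H$ they form an explicit two-parameter family of singly periodic surfaces, which joins the vertical unduloids to the horizontal ones through tilted unduloids of every slope. We also prove that every properly embedded annular end with $H>\frac12$ converges exponentially to one of these surfaces. No symmetry, curvature bound or asymptotic condition is assumed.
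\end{abstract}

\maketitle

\section{Introduction}

\noindent The global theory of surfaces with non-zero constant mean curvature in $\R^3$ rests on the description of their properly embedded annular ends. Meeks \cite{Mee} showed that such an end lies in a solid cylinder. Korevaar, Kusner and Solomon \cite{KKS} then proved that it converges exponentially to a Delaunay unduloid, and that the unduloids are the only properly embedded annuli. There is a parallel theory in $\H^3$ \cite{KKMS}. The proofs use reflections in planes of every direction and end by producing an axis of revolution. In $\H^2\times\R$ one can only reflect in vertical planes and horizontal slices, and only vertical geodesics are axes of revolution.

We will deal with surfaces of constant mean curvature $H>\frac12$ in $\H^2\times\R$ ($H$-surfaces for short). This is the range in which $H$-spheres exist. Three kinds of properly embedded $H$-annuli are known:
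the rotational unduloids \cite{HH}; the cylinders invariant under all translations along a geodesic of arbitrary slope \cite{Onn,V1}; and the horizontal unduloids of Manzano and Torralbo \cite{MT1,MT2}. The horizontal cylinders are the extremal surfaces for Manzano's estimates on $H$-bigraphs of small height \cite{Man}. Vr\v{z}ina \cite{V2} studied the existence of unduloids with a tilted axis and reduced it to a uniqueness question for minimal annuli in Berger spheres. As far as we know, their existence has remained open.

Less is known about uniqueness. Nelli and Rosenberg \cite{NR} for $H>1/\sqrt3$, and Espinar, G\'alvez and Rosenberg \cite{EGR} for $H>\frac12$, ruled out properly embedded $H$-surfaces with finite topology and one end. Mazet \cite{Maz} proved that those with finite topology which lie in a \emph{vertical} solid cylinder are rotational.

Proposition \ref{prop:unduloids} and Theorems \ref{thm:annuli} and \ref{thm:ends} give the following results for every $H>\frac12$.
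\begin{itemize}
\item There is a family $\U_{\Lambda,\alpha}$, with $\Lambda\geq1$ and $0\leq\alpha\leq\frac\pi2$, of properly embedded, singly periodic $H$-annuli, which we call \emph{unduloids}. The cylinders correspond to $\Lambda=1$. For each $\Lambda>1$ the period takes every slope as $\alpha$ varies.
\item Every properly embedded $H$-annulus in $\H^2\times\R$ is congruent to exactly one $\U_{\Lambda,\alpha}$.
\item Every properly embedded annular $H$-end in $\H^2\times\R$ converges exponentially to an unduloid.
\end{itemize}

Two tools replace the missing isometries. The first is a Jacobi function built from the Abresch--Rosenberg differential \cite{AR} and the angle function. A single plane of Alexandrov symmetry forces it to vanish, and its vanishing turns the structure equations into an ODE system. It plays the role that Shiffman's function \cite{Shi} has for minimal annuli (see also \cite{HKS}), and in $\R^3$ it reduces to a Jacobi function of Pinkall and Sterling \cite{PS}. The second tool is a conserved quantity, obtained from the holonomy of Daniel's sister surfaces \cite{Dan}, which locates the axis of a vertical end as the torque does in $\R^3$.

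The examples are constructed in Section \ref{sec:examples}. Section \ref{sec:estimates} contains area and curvature estimates, obtained by adapting the strategy of \cite{Mee,KKS} to ends which are not known to be straight. The two theorems are proved in Sections \ref{sec:annuli} and \ref{sec:ends}.

\section{Unduloids in $\H^2\times\R$}\label{sec:examples}

\noindent We fix $H>\frac12$ and put $\e=\frac1{4H}$, so that $\e<H$. On an $H$-surface, $N$ is the unit normal in the direction of the mean curvature vector, $A$ is the shape operator and $h$ is the height function. The parallel vertical field splits as $\xi=T+\nu N$.

Each vertical plane $P$ has Fermi coordinates $(x,y,z)$, in which $P=\{y=0\}$, $\xi=\p_z$, and the metric is $\cosh^2y\,dx^2+dy^2+dz^2$. The plane $P$ is flat. The translations of $(x,z)$ are isometries, which we call \emph{translations along $P$}.

\subsection{A Jacobi function}
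Let $X(u,v)$ be a conformal $H$-immersion with metric $r^2(du^2+dv^2)$. Put $w=u+iv$, $e_1=X_u/r$, $e_2=X_v/r$ and $T=T_1e_1+T_2e_2$, with $N=e_1\times e_2$. If $p\,dw^2$ is the Hopf differential, then $Q=(2Hp+h_w^2)\,dw^2$ is holomorphic \cite{AR}. Suppose that $Q=-Hm\,dw^2$ for a real constant $m$, and define
\[
a=H-\e(1-\nu^2)>0,\qquad \rho_\pm=ra\pm\frac mr,\qquad S_1\,du+S_2\,dv=d\log r-2\e\nu\,dh .
\]
The assumption on $Q$ means that
\begin{equation}\label{eq:A}
rA_{11}=\rho_-+2\e rT_2^2,\qquad rA_{22}=\rho_++2\e rT_1^2,\qquad rA_{12}=-2\e rT_1T_2 .
\end{equation}
Hence each vector $e$ of the frame $\{e_1,e_2,N\}$ satisfies
\begin{equation}\label{eq:frame}
\begin{aligned}
\nb_ue&=(-\rho_-e_2-S_2N-2\e rT_2\,\xi)\times e,\\
\nb_ve&=(\rho_+e_1+S_1N+2\e rT_1\,\xi)\times e .
\end{aligned}
\end{equation}
The equations $\nabla T=\nu A$ and $\nabla\nu=-AT$, which say that $\xi$ is parallel, become
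\begin{equation}\label{eq:T}
\begin{aligned}
(T_1)_u&=\nu\rho_--S_2T_2,& (T_2)_u&=S_2T_1,& \nu_u&=-T_1\rho_-,\\
(T_1)_v&=S_1T_2,& (T_2)_v&=\nu\rho_+-S_1T_1,& \nu_v&=-T_2\rho_+ .
\end{aligned}
\end{equation}
Let $\Delta_0=\p_u^2+\p_v^2$. We have $\Delta_0h=2Hr^2\nu$ and $r^2\det A=\rho_+\rho_-+2\e r(T_1^2\rho_-+T_2^2\rho_+)$. So the Gauss equation $\Delta_0\log r=r^2(\nu^2-\det A)$ becomes
\begin{equation}\label{eq:gauss}
(S_1)_u+(S_2)_v=-\rho_+\rho_- .
\end{equation}
Given \eqref{eq:T}, the Codazzi equation is equivalent to the holomorphicity of $Q$. By the fundamental theorem in \cite{Dan}, any solution $(r,T_1,T_2,\nu)$ of \eqref{eq:T} and \eqref{eq:gauss} on $\R^2$ with $T_1^2+T_2^2+\nu^2=1$ comes from an $H$-immersion, unique up to isometries.

Differentiating the definitions and using \eqref{eq:T}, we also get
\begin{equation}\label{eq:rho}
\begin{gathered}
(\rho_+)_u=S_1\rho_-,\qquad (\rho_+)_v=S_2\rho_--4\e m\nu T_2,\\
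(\rho_-)_u=S_1\rho_++4\e m\nu T_1,\qquad (\rho_-)_v=S_2\rho_+,\\
(S_1)_v-(S_2)_u=4\e mT_1T_2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:jacobi}
$S_2$ is a Jacobi function.
\end{lemma}

\begin{proof}
By \eqref{eq:T}--\eqref{eq:rho},
\[
\Delta_0S_2=-(\rho_+\rho_-)_v-4\e m(T_1T_2)_u=-\big(\rho_+^2+\rho_-^2+4\e m(T_1^2-T_2^2)\big)S_2 .
\]
By \eqref{eq:A}, the factor in parentheses equals $r^2(|A|^2-1+\nu^2)=r^2(|A|^2+\mathrm{Ric}(N))$.
\end{proof}

\subsection{Surfaces with $S_2=0$}
Let $m=1$ and $S_2=0$. In terms of $\tau=\nu+iT_1$ and $\zeta=S_1+i\rho_+$, the above equations read
\begin{equation}\label{eq:ode}
\begin{aligned}
\tau_u&=i\rho_-\tau,& \tau_v&=iT_2\zeta,\\
\zeta_u&=i\rho_-\zeta,& \zeta_v&=-4i\e T_2\tau,\\
(T_2)_u&=0,& (T_2)_v&=\im(\bar\tau\zeta),\\
(\rho_-)_u&=\tfrac12\im(\zeta^2+4\e\tau^2),\qquad& (\rho_-)_v&=0 .
\end{aligned}
\end{equation}
The $v$-flow commutes with the simultaneous rotations of $\tau$ and $\zeta$, and it preserves $\rho_-$ and $\zeta^2+4\e\tau^2$. Therefore the two flows commute. They preserve the constraints
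\[
|\tau|^2+T_2^2=1,\qquad \rho_+^2-\rho_-^2=4a,\qquad \rho_+>0,
\]
and they have the first integrals $\re(\bar\tau\zeta)$ and $|\zeta|^2+4\e T_2^2$. Thus every initial value satisfying the constraints gives a bounded solution on $\R^2$. Setting $r=2/(\rho_+-\rho_-)$, we recover the definitions of $\rho_\pm$ and $S_1$, with $S_2=0$. So we obtain an $H$-immersion $X$ of $\R^2$.

We only need the solutions with $T_2=0$ on $v=0$. On that line $\tau=e^{i\psi}$, and $\bar\tau\zeta=c+ib$ is constant. Replacing $(u,v)$ by $(-u,-v)$ and $\xi$ by $-\xi$ if necessary, we may assume $b,c\geq0$. On $v=0$ we have $\rho_+=b\cos\psi+c\sin\psi$ and
\begin{equation}\label{eq:pendulum}
\psi_u=\rho_-,\qquad (\rho_-)_u=\tfrac12U'(\psi),\qquad \rho_-^2=U(\psi):=\rho_+^2-4a .
\end{equation}
Define the angle $\omega$ and the constants $\Lambda$ and $\alpha\in[0,\frac\pi2]$ by
\[
\sqrt a\,e^{i\omega}=\sqrt H\cos\psi+i\sqrt{H-\e}\,\sin\psi,\qquad
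\Lambda e^{i\alpha}=\frac b{2\sqrt H}+\frac{ic}{2\sqrt{H-\e}} .
\]
Then $\rho_+=2\sqrt a\,\Lambda\cos(\omega-\alpha)$ and $U=4a(\Lambda^2\cos^2(\omega-\alpha)-1)$. So a solution exists if and only if $\Lambda\geq1$, and it is unique up to a shift of $u$. If $\Lambda=1$, then $\psi$ is constant. If $\Lambda>1$, then $\psi$ oscillates periodically over the interval $\Lambda\cos(\omega-\alpha)\geq1$, whose length is less than $\pi$. In both cases the whole solution is periodic in $u$. We denote the image of $X$ by $\U_{\Lambda,\alpha}$.

\begin{proposition}\label{prop:unduloids}
The surfaces $\U_{\Lambda,\alpha}$ are pairwise non-congruent, properly embedded $H$-annuli. Each is symmetric with respect to a vertical plane $P$ and invariant under a translation along $P$. Moreover:
\begin{itemize}
\item[i)] The translation is horizontal if and only if $\alpha=0$. It is vertical if and only if $\alpha=\frac\pi2$, and then the surface is rotational. For fixed $\Lambda$, every slope occurs.
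\item[ii)] The two curves $\U_{\Lambda,\alpha}\cap P$ are straight lines if and only if $\Lambda=1$.
\end{itemize}
\end{proposition}

\begin{proof}
The function $T_2$ depends only on $v$ and satisfies
\begin{equation}\label{eq:T2}
T_2''=-(|\zeta|^2+4\e|\tau|^2)\,T_2,\qquad T_2(0)=0,\quad T_2'(0)=b .
\end{equation}
If $b=0$, then $h_v=0$ and the solution does not depend on $v$. So the $v$-curves are orbits of a one-parameter group of isometries of $\H^2$. Where $\psi=\frac\pi2$, the geodesic curvature of the orbit is
\begin{equation}\label{eq:k}
k=A_{22}=H+\e+r^{-2}>1 .
\end{equation}
Hence the group consists of rotations. As $h_u=r\sin\psi>0$, we get an embedded rotational unduloid or cylinder.

Assume from now on that $b>0$. Since $|\zeta|^2\geq4(H-\e)$, equation \eqref{eq:T2} shows that $T_2$ has a first positive zero $V$. Put
\[
\ell=rT_2,\qquad K=\rho_+e_1+S_1N+2\e\ell\,\xi\times N,\qquad Z=\xi\times K .
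\]
We have $\ell_u=\ell(S_1+2\e r\nu T_1)$ and $\ell_v=2\e r\nu T_2\ell+r(\nu\rho_+-S_1T_1)$. Therefore
\begin{equation}\label{eq:Z}
Z=\frac{\ell_u}r\,e_1+\frac{\ell_v}r\,e_2-T_2\big(\rho_++2\e r(1-\nu^2)\big)N .
\end{equation}
From \eqref{eq:frame} and \eqref{eq:ode},
\begin{align*}
\nb_uK&=2\e\,\xi\times(\ell_uN-\ell\rho_-e_1-\ell K),\\
\nb_vK&=2\e\,\xi\times(\ell_vN-\ell\rho_-e_2+rT_1K).
\end{align*}
Since $\rho_++\rho_-+2\e r|T|^2=2Hr$, the vectors in parentheses are, modulo $\xi$, equal to $-2H\ell X_u$ and $-2H\ell X_v$. Thus $d\ell=\langle Z,dX\rangle$ and $\nb Z=\ell\,(dX)^{\rm hor}$. This linear system is the one satisfied by a linear function on the hyperboloid $\H^2\subset\R^{2,1}$ and its gradient. On $v=0$ we have $\ell=0$ and $Z=be_2$. So there is a vertical plane $P$ in whose Fermi coordinates
\[
rT_2=b\sinh y,\qquad Z=b\cosh y\,\p_y .
\]

By \eqref{eq:Z}, the surface meets $P$ orthogonally along $v=0$ and $v=V$. The system \eqref{eq:ode} is invariant under $(v,T_2)\mapsto(-v,-T_2)$, so the reflections in these two lines are both induced by the reflection in $P$. Hence $X$ is $2V$-periodic in $v$.

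The period in $u$ is induced by an isometry which preserves $y$, $\xi$ and the orientation, that is, by a translation along $P$. With a suitable orientation of $x$, we have $x_u+iz_u=re^{i\psi}$ on $v=0$. For $\Lambda>1$, use $r=(\rho_++\rho_-)/2a$ and $d\omega=\sqrt{H(H-\e)}\,d\psi/a$. The translation vector is
\[
\frac1{\sqrt{H(H-\e)}}\int_{-t_0}^{t_0}\frac{\Lambda\cos t}{\sqrt{\Lambda^2\cos^2t-1}}\;e^{i\psi}\big|_{\omega=\alpha+t}\,dt,
\qquad t_0=\arccos\tfrac1\Lambda .
\]
Now $\cos\psi$ is an odd increasing function of $\cos\omega$, and $\sin\psi$ is an odd increasing function of $\sin\omega$. Pairing $t$ with $-t$, we see that the two components of this vector have the signs of $\cos\alpha$ and $\sin\alpha$. For $\Lambda=1$ the same is clear. This gives i), by continuity in $\alpha$. Item ii) follows from \eqref{eq:pendulum}, which also holds on $v=V$ with $-b$ in place of $b$.

To prove embeddedness, project the strip $0\leq v\leq V$ to $P$ by $(x,z)$. By \eqref{eq:Z}, the Jacobian does not vanish in the interior. Near a boundary point the map is a homeomorphism onto a half-disk, because the surface is orthogonal to $P$ there and transverse to $\p_y$ nearby. Both boundary curves are graphs over lines, since $\psi$ varies by less than $\pi$. Dividing by the period, we get a map from a compact annulus to a cylinder which sends the boundary components to simple essential curves. The number of preimages of a generic point is the difference of two numbers in $\{0,1\}$, which record on which side of each curve the point lies. So the curves are disjoint and the map is injective. Thus $\U_{\Lambda,\alpha}$ is the union of a graph in $y\geq0$ and its mirror image, and it is embedded. It is proper by periodicity.

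Finally, $Q$ determines $(u,v)$ up to signs and translations. Hence $c^2$ and $b^2+c^2=|\zeta|^2+4\e T_2^2$ are invariant under congruence.
\end{proof}

\section{Estimates for annular ends}\label{sec:estimates}

\noindent In this section $E\cong[0,\infty)\times\Sp^1$ is a properly embedded $H$-surface. We write $C$ and $\delta$ for positive constants that may change from line to line. A \emph{half-space} is closed and bounded by a vertical plane or a slice. When we take components, we tacitly perturb it to be transverse to $E$ and $\p E$.

There is $d=d(H)$ such that a compact connected embedded $H$-surface in a half-space $\Pi$, with non-empty boundary in $\p\Pi$, stays at distance less than $d$ from $\p\Pi$. For vertical planes this is proved in \cite{EGR}. For slices it follows from the height estimate for graphs \cite{AEG} and Alexandrov reflection. We will use it in the following form.
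\begin{itemize}
\item[(H)] If $p\in E\cap\Pi$ is at distance at least $d$ from $\p\Pi$, then its component in $E\cap\Pi$ is non-compact or meets $\p E$.
\end{itemize}
Fix $R$ such that an $H$-sphere lies at distance less than $R$ from its center. The next lemma is the linking argument of Meeks \cite{Mee}.

\begin{lemma}\label{lem:link}
Let $\Gamma$ be a null-homologous $1$-cycle in $E$, and let $\sigma$ be a closed curve at distance greater than $R$ from $\Gamma$. Then their linking number is zero.
\end{lemma}

\begin{proof}
In general position, $\Gamma$ is an integer combination of boundaries of compact regions $D\subset E$ with $\p D\subset\Gamma$. Suppose that $\sigma\cdot D\neq0$ for one of them. Cut the complement of $\Gamma$ along $D$ and glue infinitely many copies in a row. In the resulting cyclic cover, a lift $D_0$ of $D$ separates, and $N$ points to one of its sides.

Move a solid $H$-sphere repeatedly around $\sigma$ and lift the motion. The lift passes from one side of $D_0$ to the other. Running it in the suitable direction, we find a first contact from the side to which $N$ points. By the maximum principle $E$ is contained in the sphere, which is absurd.
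\end{proof}

\begin{lemma}\label{lem:shape}
The projection of $E$ to $\H^2$ is bounded or converges to an ideal point $p_\infty$. Let $P$ be any vertical plane in the first case, and any vertical plane through $p_\infty$ in the second. After changing the signs of $x$ and $z$ if necessary, $y$ is bounded on $E$, and each of $x,z$ is bounded or tends to $+\infty$. Moreover, with $f=x+z$, all $p,q\in E$ satisfy
\begin{equation}\label{eq:monotone}
f(p)\leq f(q)\quad\Longrightarrow\quad x(p)\leq x(q)+C\ \text{ and }\ z(p)\leq z(q)+C .
\end{equation}
\end{lemma}

\begin{proof}
First, $E$ cannot contain proper rays in two half-spaces at distance greater than $2R$. Otherwise, join the initial points of the rays by an arc $\beta\subset E$. In the plane halfway between the half-spaces take a very large disk $\Delta$, compared with $\beta\cup\p E$. Join far points of the rays by an arc in $E$ far from $\Delta$. Adding a multiple of $\p E$ to the resulting loop gives a null-homologous cycle which links $\p\Delta$ once. This contradicts Lemma \ref{lem:link}.

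Suppose that $E\cap\Pi$ has points arbitrarily far from $\p\Pi$. Only finitely many components meet $\p E$, so by (H) some component is non-compact. Then $E\cap\Pi'$ is compact for each half-space $\Pi'$ at distance greater than $2R+d$ from $\Pi$. Indeed, enlarge $\Pi'$ by pushing its boundary a distance $d$ towards $\Pi$. All components of $E$ in the larger half-space are compact, and those reaching $\Pi'$ meet $\p E$.

For slices, this says that $z$ is bounded or tends to $\pm\infty$. If the projection of $E$ accumulates at an ideal point $p_\infty$, it says that $E\cap\Pi'$ is compact for every vertical half-space whose ideal closure omits $p_\infty$. So the projection converges to $p_\infty$. By (H), it stays within distance $d$ of the convex hull of $p_\infty$ and the projection of $\p E$. Hence $y$ is bounded.

It remains to exclude points $p,q\in E$ for which $x(q)-x(p)$ and $z(p)-z(q)$ are both very large. We may assume that $x,z\to+\infty$. By (H), there are paths in $E$
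\begin{itemize}
\item from $p$ to $\p E$ in $\{x\leq x(p)+d\}$, and from $p$ to infinity in $\{z\geq z(p)-d\}$;
\item from $q$ to $\p E$ in $\{z\leq z(q)+d\}$, and from $q$ to infinity in $\{x\geq x(q)-d\}$.
\end{itemize}
Close them up with an arc of $\p E$ and an arc on which $x$ and $z$ are huge. Add a multiple of $\p E$ to get a null-homologous cycle. Consider the $y$-line over the midpoint of $(x(p),z(p))$ and $(x(q),z(q))$. The cycle winds once around this line and is far from it. Closing up a long segment of the line far from the cycle, we contradict Lemma \ref{lem:link}.
\end{proof}

A conformal $H$-immersion $X$ of $\Sigma=\R\times(\R/2\pi\mathbb Z)$ is a \emph{tame annulus} if, in the Fermi coordinates of some vertical plane $P$, the following hold.
\begin{itemize}
\item[(T1)] The functions $r$, $1/r$, $|A|$ and $y$ are bounded.
\item[(T2)] $f(X(u',v'))-f(X(u,v))\geq\delta(u'-u)-C$ whenever $u'\geq u$.
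\item[(T3)] $X(\Sigma)$ is the boundary of an open set $W$ lying within distance $R$ of it, and $(p,t)\mapsto\exp(tN(p))$ embeds $\Sigma\times(0,\delta)$ in $W$.
\end{itemize}
A \emph{tame end} is defined in the same way on $u\geq0$, with (T3) required outside a compact set. If the projection to $\H^2$ is bounded, any vertical plane can serve as $P$. A tame annulus may touch itself, but by (T3) two points with the same image have opposite normals.

By elliptic estimates, (T1) bounds all derivatives of $X$. Let $|u_n|\to\infty$. After suitable translations along $P$, a subsequence of $X(u+u_n,v)$ converges smoothly on compact sets to a tame annulus. We call it a \emph{limit} of $X$. If the projection is bounded, we use vertical translations only.

\begin{proposition}\label{prop:tame}
Every properly embedded annular $H$-end is tame.
\end{proposition}

\begin{proof}
\emph{The region $W$.} For large $t_0$, the non-compact component of $E\cap\{f\geq t_0\}$ separates $\{f\geq t_0\}$. Let $W$ be the side to which $N$ points, intersected with $\{f>t_0+2R\}$. Every point of $W$ is within distance $R$ of $E$. Otherwise we could move an $H$-sphere until it touches $E$ from that side. So $\p W$ agrees with $E$ outside a compact set, and \eqref{eq:monotone} holds on $E\cup W$. In particular, the part of $E\cup W$ with $t\leq f\leq t+1$ has uniformly bounded diameter.

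When $f$ increases by $L$, one of $x,z$ increases by at least $L/2$. So \eqref{eq:monotone} gives a constant $L$ with the following property. For each large $t$ there are $\chi\in\{x,z\}$, unbounded on $E$, and $s\in\R$ such that on $E\cup W$
\begin{equation}\label{eq:slab}
\chi<s-d\ \text{ where }f\leq t,\qquad \chi>s+1+d\ \text{ where }f\geq t+L .
\end{equation}
Together with (H), this implies:
\begin{itemize}
\item[(C)] Each point $p\in E$ with $f(p)$ large is joined in $E$ to infinity within $\{f>f(p)-L\}$, and to $\p E$ within $\{f<f(p)+L\}$.
\end{itemize}

\emph{Area.} Recall the flux of a Killing field $K$ across a cycle $\gamma\subset E$:
\[
\Phi_\gamma(K)=\int_\gamma\langle K,\eta\rangle-2H\int_\Delta\langle K,n\rangle .
\]
Here $\eta$ is the conormal, and $\Delta$ is a $2$-chain spanning $\gamma$ with compatible normal $n$. The flux depends only on the homology class of $\gamma$ \cite{KKS}. Take $K=\p_\chi$ and $\gamma=E\cap\{\chi=s'\}$, spanned by $W\cap\{\chi=s'\}$. Then $\langle K,\eta\rangle=|K|^2|\nabla\chi|\geq|\nabla\chi|$. Integrating over $s'\in[s,s+1]$, with $s$ as in \eqref{eq:slab}, we get
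\[
\int_{E\cap\{s\leq\chi\leq s+1\}}|\nabla\chi|^2\leq C+2H\,\mathrm{Vol}\big(W\cap\{s\leq\chi\leq s+1\}\big)\leq C .
\]

Given $t$, cut off linearly across two such slabs, one on each side of $\{t\leq f\leq t+1\}$. This gives a function $\varphi$ on $\overline W$ which equals $1$ for $t\leq f\leq t+1$, has support of bounded diameter, and satisfies $\int_E|\nabla\varphi|^2\leq C$. Let $\mathcal V$ be the gradient of half the squared distance to a point of this support. The ambient curvature is non-positive, so $\dv_E\mathcal V\geq2$. Therefore
\[
2\int_E\varphi^2-C\int_E\varphi|\nabla\varphi|\leq\int_E\dv_E(\varphi^2\mathcal V)=2H\int_W\dv(\varphi^2\mathcal V)\leq C .
\]
It follows that
\begin{equation}\label{eq:area}
\mathrm{Area}\big(E\cap\{t\leq f\leq t+1\}\big)\leq C\qquad\text{for all }t .
\end{equation}

\emph{Curvature.} Suppose that $|A|$ is unbounded. Rescale by $\lambda_n=|A|(p_n)\to\infty$ around points $p_n$ of almost maximal curvature. By \eqref{eq:area} and the monotonicity formula, we obtain a non-flat, properly embedded minimal surface in $\R^3$ with quadratic area growth. The approximating sheets are ordered, so its compact pieces embed in $E$. Thus it has genus zero. By \cite{MPR} it is a catenoid, a helicoid or a Riemann example, and the area growth leaves only the catenoid.

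Let $\gamma_n\subset E$ be simple closed curves converging to its waist after rescaling. Let $K_0$ be the infinitesimal rotation about the vertical line through $p_n$. Let $K_1,K_2$ be the unit infinitesimal translations along two orthogonal horizontal geodesics through $p_n$. Consider
\[
\Phi_{\gamma_n}(\xi)^2+\Phi_{\gamma_n}(K_1)^2+\Phi_{\gamma_n}(K_2)^2-\Phi_{\gamma_n}(K_0)^2 .
\]
By the invariance of the Killing form of $\mathfrak{so}(2,1)$, this number depends only on whether $\gamma_n$ is essential in $E$. So it takes at most two values. But after multiplication by $\lambda_n^2$ it converges to the squared length of the flux of the catenoid, which is positive and finite. This is a contradiction.

\emph{Conformal factor.} By \eqref{eq:area}, $E$ is parabolic, so it is conformally a half-cylinder with coordinate $w$. Since $|A|$ is bounded, each point far from $\p E$ is the center of an injective, uniformly bi-Lipschitz conformal chart on the unit disk. There $w$ is univalent, and its image contains no disk of radius greater than $\pi$. Koebe's theorems show that $r\geq\delta$, and that $r$ changes by a bounded factor over bounded intrinsic distances.

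Given $p$, the coarea formula provides essential simple loops $\Gamma_\pm$ of bounded length, in levels of $f$ within $1$ of $f(p)\pm(L+2)$. By (C), $p$ lies in the annulus between them, and $|f-f(p)|\leq2L+3$ on that annulus. By \eqref{eq:area} and the bound on $|A|$, the intrinsic distance from $p$ to $\Gamma_+$ is bounded. The flat length of $\Gamma_+$ is at least $2\pi$, so $r\leq C$ at some point of $\Gamma_+$, and hence at $p$. This proves (T1).

Now $f$ has bounded oscillation on each circle $u=\text{const}$. By (C), on the annulus between two such circles $f$ stays between its values on them, up to a bounded error. The area of this annulus is at least $\delta(u'-u)$, so \eqref{eq:area} gives (T2).

\emph{The collar.} We argue as in \cite{MTi}. If (T3) fails, there are balls in $W$ with radii tending to zero which touch $E$ at two points. The two sheets converge to ordered, tangent $H$-graphs whose mean curvature vectors point towards each other. This is impossible.
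\end{proof}

\section{Classification of embedded annuli}\label{sec:annuli}

\noindent In the Fermi coordinates of $P$, the Killing field
\[
Y=\cosh x\,\p_y-\sinh x\tanh y\,\p_x
\]
generates the translations along a horizontal geodesic orthogonal to $P$. Let $P_s$ be the image of $P$ under its flow at time $s$. A tame annulus is a \emph{bigraph} if it is symmetric with respect to $P$ and the Jacobi function $j=-\langle Y,N\rangle$ is non-negative where $y>0$.

On a bigraph, the reflection in $P$ induces an anticonformal involution of the cylinder, since $(X,N)$ is injective. It preserves $f$, hence each end, so we may assume that it is $v\mapsto-v$.

Only the lines $v=0,\pi$ are mapped into $P$. Any other such point would give a double point with normals $\pm\p_y$. As $H>0$, the sheet with normal $\p_y$ would contain nearby points with $y>0$ and $j<0$.

So we may assume $y>0$ for $0<v<\pi$. Also $j\not\equiv0$, because $y$ is unbounded on the orbits of $Y$. By the maximum principle, $j>0$ for $0<v<\pi$, and $j_v\neq0$ on $v=0,\pi$.

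\begin{lemma}\label{lem:liouville}
On a tame bigraph, every bounded Jacobi function $\phi$ which is odd in $v$ is a multiple of $j$.
\end{lemma}

\begin{proof}
This is the Liouville argument of \cite{BCN}. The quotient $g=\phi/j$ is smooth and satisfies $\dv(j^2\nabla g)=0$. For a cut-off function $\varphi(u)$ this gives $\int\varphi^2j^2|\nabla g|^2\leq4\int\phi^2|\nabla\varphi|^2$. The right-hand side tends to zero along suitable cut-offs increasing to $1$.
\end{proof}

\begin{proposition}\label{prop:bigraph}
Every tame bigraph is an unduloid.
\end{proposition}

\begin{proof}
By (T1), $Q/dw^2$ is a bounded holomorphic function on the cylinder, so it is constant. It is real by symmetry. Thus $Q=-Hm\,dw^2$, and the formulas of Section \ref{sec:examples} apply. On the lines $v=0,\pi$ we have $T_2=0$, $\nu+iT_1=e^{i\psi}$ and $\psi_u=\rho_-$. Up to a sign and a constant, $\psi$ is the tangent angle of the corresponding curve in the flat plane $P$.

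We claim that $\psi$ is bounded on both lines. By (T3), a parallel curve $\gamma\subset W\cap P$ at small distance has the same tangent angle and satisfies $|\gamma(u')-\gamma(u)|\geq\delta\min(1,|u'-u|)$. The direction of $\gamma(u')-\gamma(u)$ has a continuous angle on the half-plane $u'\geq u$, which is the tangent angle on $u'=u$. This angle is Lipschitz on each strip $0\leq u'-u\leq L$. For $L$ large it is bounded on the line $u'=u+L$, since (T2) keeps the direction in the half-circle $df>0$. The claim follows.

If $m\leq0$, then $\psi_u=ra-m/r\geq\delta$, contrary to the claim. So $m>0$ and $\rho_+\geq\delta$.

By Lemmas \ref{lem:jacobi} and \ref{lem:liouville}, $S_2=\lambda j$ for some $\lambda\in\R$. By \eqref{eq:rho},
\[
\lambda\int_0^t\!\!\int_0^\pi j\rho_+\,dv\,du=\int_0^t\big(\rho_-(u,\pi)-\rho_-(u,0)\big)\,du ,
\]
and the right-hand side is bounded in $t$ by the claim. On the other hand, $y$ is bounded, so there are points with $u\to+\infty$ at which $\nabla y\to0$. On disks of a fixed small radius about them, $N$ is close to $\pm\p_y$ and $|j|\geq\frac12$. So the integral on the left diverges, and $\lambda=0$.

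After rescaling $w$ so that $m=1$, we have a solution of \eqref{eq:ode} with $T_2=0$ on $v=0$. Hence $X$ covers an unduloid. The degree is one because $(X,N)$ is injective.
\end{proof}

Along a vertical end, Alexandrov reflection may stop at infinity, and the flux does not detect where the axis is. We now construct a quantity that does.

Let $X$ be an $H$-immersion of an annulus. On the pullback of $T\H^2$ consider the connection $\nb$, the rotation $J=\xi\times\cdot\,$, and the form $\vartheta=(dX)^{\rm hor}$. With $*du=dv$ and area form $dA$, we have
\begin{gather*}
d^{\nb}\vartheta=0,\qquad d^{\nb}{*\vartheta}=2HN^{\rm hor}dA,\\
dh\wedge J\vartheta=N^{\rm hor}dA,\qquad d{*dh}=2H\nu\,dA .
\end{gather*}
For small $\theta$, define
\begin{align*}
\vartheta_\theta&=\sqrt{1-4H^2\sin^2\theta}\,(\cos\theta\,\vartheta+\sin\theta\,{*\vartheta}),\\
\nabla^\theta&=\nb-2H\sin\theta\,(\cos\theta\,dh+\sin\theta\,{*dh})\,J .
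\end{align*}
The above identities give $d^{\nabla^\theta}\vartheta_\theta=0$. The curvature of $\nabla^\theta$ is $(1-4H^2\sin^2\theta)\nu\,dA\,J$, which is $J$ times the area form of $\vartheta_\theta$. These are the structure equations of $\H^2$, so they define a map from the universal cover to $\H^2$. Up to scale, it is the projection of a sister surface \cite{Dan}.

Normalize this map so that its position and frame at a base point $p$ do not depend on $\theta$. Its holonomy around the annulus is trivial for $\theta=0$. So it is the exponential of
\[
\mathfrak m_p(\theta)=\theta F_p+\theta^2G_p+\cdots\in\mathfrak{so}(2,1).
\]
A change of base point conjugates $\mathfrak m_p(\theta)$ by an isometry which is the identity for $\theta=0$. Hence $F=F_p$ and the Lorentzian square $\langle\mathfrak m_p,\mathfrak m_p\rangle$ do not depend on $p$. If $F=0$, neither does $G=G_p$.

The holonomy is computed by solving a linear ODE along the circle through $p$. So on a tame end or annulus, $F$ and $G_p$ are bounded when read in a frame at $X(p)$, and $\mathfrak m_p$ passes to limits.

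\begin{lemma}\label{lem:axis}
Suppose that a tame end or annulus has a rotational unduloid as a limit. Then $F=0$, $G$ is a non-zero infinitesimal rotation, and the projection to $\H^2$ is bounded. Every rotational limit has the same axis as $G$.
\end{lemma}

\begin{proof}
On a rotational unduloid with $m=1$, take a parallel with $T=e_1$. Let $l$ be its length and $k$ its geodesic curvature in the slice. Its image under the map of parameter $\theta$ has speed $\cos\theta\sqrt{1-4H^2\sin^2\theta}$, and its tangent turns at the rate $k-2H\sin^2\theta$. So it runs along a circle. By \eqref{eq:k}, the holonomy is a rotation whose angle has square
\[
l^2\big((k-2H\sin^2\theta)^2-\cos^2\theta\,(1-4H^2\sin^2\theta)\big)=4\pi^2-\frac{4Hl^2}{r^2}\sin^2\theta .
\]
Thus, for the unduloid, $F=0$ and $G$ is a non-zero rotation about the axis. In particular $G$ is timelike.

For the given surface, $\langle\mathfrak m_p,\mathfrak m_p\rangle$ is the same as for its limit, so it is $O(\theta^4)$. Hence $\langle F,F\rangle=\langle F,G_p\rangle=0$ for all $p$. By the convergence to the limit, $G_p$ is timelike for some $p$. A null vector orthogonal to a timelike one vanishes, so $F=0$. Then $G$ is a fixed non-zero infinitesimal rotation which is bounded along the surface, so the projection is bounded. Vertical translations do not change $G$, which proves the last assertion.
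\end{proof}

The next statement, for embedded surfaces, is contained in Mazet's theorem \cite{Maz}. We need it for limits as well.

\begin{proposition}\label{prop:vertical}
A tame annulus $\Sigma$ with bounded projection is a rotational unduloid.
\end{proposition}

\begin{proof}
A \emph{chord} is a component of the intersection of $W$ with an orbit of $Y$. Parametrize the orbits by the index $s$ of the planes $P_s$, and let $s^*$ be the supremum of the midpoints of the chords. The reflection in $P_{s^*}$ maps the part of $W$ beyond $P_{s^*}$ into $W$, and $j\geq0$ beyond $P_{s^*}$.

Choose chords whose midpoints tend to $s^*$, and translate them vertically so that they converge. The translated surfaces converge to a translate or a limit $\Sigma'$ of $\Sigma$, which has the same two properties. If the limit chord has positive length, the reflected part of $\Sigma'$ touches $\Sigma'$ from inside at the initial point of the chord. If it is a single point, (T3) shows that the endpoints were on the same sheet, so $\Sigma'$ is orthogonal to $P_{s^*}$ there. By the interior or the boundary maximum principle and analyticity, $\Sigma'$ is symmetric with respect to $P_{s^*}$.

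By Propositions \ref{prop:bigraph} and \ref{prop:unduloids}, $\Sigma'$ is a rotational unduloid, and its axis lies in $P_{s^*}$. If $\Sigma'$ is a translate of $\Sigma$, we are done. Otherwise Lemma \ref{lem:axis} shows that $P_{s^*}$ contains the axis of $G$. The same argument applies to the infimum $s_*$ of the midpoints, so $s_*=s^*$. Hence $\Sigma$ itself is a bigraph, and Propositions \ref{prop:bigraph} and \ref{prop:unduloids} finish the proof.
\end{proof}

\begin{theorem}\label{thm:annuli}
Every properly embedded annulus in $\H^2\times\R$ with constant mean curvature $H>\frac12$ is congruent to exactly one of the unduloids $\U_{\Lambda,\alpha}$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the annulus, and let $W$ be the component of its complement to which $N$ points. Apply Lemma \ref{lem:shape} to both ends, with a plane $P$ through their ideal points, if there are any. By the distance estimate behind (H), neither $x$ nor $z$ tends to the same infinity on both ends. So one choice of signs serves for one end, and the opposite choice for the other. By Proposition \ref{prop:tame}, $\Sigma$ satisfies (T1) and (T2), and (T3) follows as in its proof.

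Suppose that one end has bounded projection. Its limits are rotational by Proposition \ref{prop:vertical}. By Lemma \ref{lem:axis}, all of $\Sigma$ has bounded projection, so $\Sigma$ is a rotational unduloid.

Otherwise the two ends converge to the two ideal points of $P$. For $s\neq0$, the part of $\Sigma$ on the far side of $P_s$ is then compact. Alexandrov reflection in the planes $P_s$ cannot stop at $s\neq0$, since $\Sigma$ would be compact. It therefore reaches $P$ from both sides, so $\Sigma$ is a bigraph. We conclude by Propositions \ref{prop:bigraph} and \ref{prop:unduloids}.
\end{proof}

\section{Asymptotic behaviour of the ends}\label{sec:ends}

\noindent Let $E$ again be a properly embedded annular $H$-end. It is tame by Proposition \ref{prop:tame}. As all derivatives are bounded, exponential decay of a function will imply that of its derivatives, by interpolation.

\begin{lemma}\label{lem:limits}
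All limits of $E$ are unduloids. If the projection of $E$ is bounded, they are rotational and have a common axis. Otherwise they are non-rotational bigraphs, and the mirror image of $E$ in $P$ is, for large $u$, a normal graph of size $O(e^{-\delta u})$ over $E$.
\end{lemma}

\begin{proof}
The bounded case follows from Proposition \ref{prop:vertical} and Lemma \ref{lem:axis}.

In the other case, let $B$ be a vertical solid cylinder containing $\p E$ and the set where $E$ and $\p W$ differ. Let $\Pi$ be a vertical half-space at distance greater than $d$ from $B$, whose ideal closure omits $p_\infty$. Then $W\cap\Pi$ is bounded. By (H) it lies within distance $d$ of $\p\Pi$, so its mirror image in $\p\Pi$ misses $B$. Since $E$ contains no closed surface, Alexandrov reflection shows that this mirror image is contained in $W$.

This applies to the far side of any $P_s$, $s\neq0$, once it is translated far enough in the direction of $x$. Hence all limits are bigraphs, and so unduloids. None is rotational, by Lemma \ref{lem:axis}. Consequently $x$ cannot have bounded oscillation on longer and longer intervals of $u$. With \eqref{eq:monotone}, this gives $x\geq\delta u-C$.

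Now use the half-plane model $\{(x_1,x_2):x_2>0\}$, with $p_\infty=\infty$ and $P=\{x_1=0\}$. By approximation, the reflection property holds for the half-spaces $\{\pm x_1\geq s\}$ with $s\geq s_0$. So the chords of $W$ in the direction of $x_1$ have their midpoints in $|x_1|\leq s_0$. Since $x_2=e^x/\cosh y$, the mirror image in $P$ of one endpoint of a chord is within distance $O(e^{-x})$ of the other. Finally, the limits are embedded and symmetric, so the mirror image of $E$ is a small normal graph over $E$ for large $u$. The estimate follows.
\end{proof}

The function $Q/dw^2$ is bounded and holomorphic, so it converges exponentially to a constant. This constant is negative, because the limits are unduloids. After a conformal change of parameter on a subend, we may thus assume that $Q=-H\,dw^2$ on a half-cylinder of some circumference. Then $S_2$ is defined on $E$ and tends to zero.

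\begin{lemma}\label{lem:decay}
$S_2=O(e^{-\delta u})$.
\end{lemma}

\begin{proof}
Consider the bounded Jacobi function $\phi_0=\langle G,N\rangle$ if the projection of $E$ is bounded, and $\phi_0=S_2$ otherwise. Fix a small $\delta_0>0$ and put
\[
\mu(t)=\sup_{u\geq t}|\phi_0|+e^{-\delta_0t}.
\]
We claim that there is $L$ with $\mu(t+L)\leq\frac12\mu(t)$ for all large $t$. If not, there are $t_n\to\infty$ and points $(u_n,v_n)$ with $u_n-t_n\to\infty$ and $|\phi_0(u_n,v_n)|\geq\frac14\mu(t_n)$. A subsequence of $\phi_0(u+u_n,v)/\mu(t_n)$ converges to a bounded Jacobi function $\phi\not\equiv0$ on a limit unduloid.

Suppose that the projection is unbounded. Up to sign, $S_2$ is a local invariant of the surface. By Lemma \ref{lem:limits}, it is odd under the reflection up to an error $o(e^{-\delta_0u})$, if $\delta_0$ is small. So $\phi$ is odd, and it is a multiple of $j$ by Lemma \ref{lem:liouville}. But $j=\cosh x$ at the maxima of $y$, so $j$ is unbounded. This is a contradiction.

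Suppose that the projection is bounded. For large $u$, $E$ is a radial graph $\varrho(\beta,z)$ about the axis of $G$, where $\beta$ is the polar angle. The function $\phi_0$ is $\varrho_\beta$ times a factor which is bounded away from $0$ and $\infty$ and becomes rotationally invariant in the limit. So $\phi$ has mean zero on each parallel. By Lemma \ref{lem:liouville}, its odd part with respect to any plane through the axis comes from a translation. Hence $\phi=\langle Y',N\rangle$, where $Y'\neq0$ generates the translations along a horizontal geodesic meeting the axis.

The ODE defining $G_p$ makes sense along a loop in any immersed surface. So $G_p$ has a first variation $\dot G$, which is linear in the variation field and depends continuously on the surface. On $E$ and on its limit, $\dot G$ vanishes on tangent fields, since these only move the loop and $F=0$. By equivariance, $\dot G(\langle K,N\rangle N)=[K,G]$ for every $K\in\mathfrak{so}(2,1)$. In particular $\dot G(\phi_0N)=0$. Passing to the limit gives $[Y',G]=0$, which is false.

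The claim is proved, so $\phi_0$ decays exponentially. In the bounded case, this makes $E$ exponentially close to a surface of revolution. The expression $S_2=r\,e_2(\rho_-)/\rho_+$ is a smooth function of the $3$-jet of the surface, because $Q$ determines $r$ and $\pm e_2$. It vanishes on surfaces of revolution, so $S_2$ decays exponentially in this case too.
\end{proof}

\begin{theorem}\label{thm:ends}
Let $E\subset\H^2\times\R$ be a properly embedded annular end with constant mean curvature $H>\frac12$. Then, outside a compact set, $E$ is a normal graph over one end of a surface congruent to some $\U_{\Lambda,\alpha}$. The graph function and all its derivatives decay exponentially.
\end{theorem}

\begin{proof}
Write $\approx$ for equality up to $O(e^{-\delta u})$. By Lemma \ref{lem:decay} and \eqref{eq:T}--\eqref{eq:rho}, the data of $E$ satisfy \eqref{eq:ode} up to such errors.

In particular, $T_2$ converges exponentially to a function of $v$. This function belongs to a limit unduloid, so it has a zero, say at $v=0$. On that line $T_2\approx0$ and $\bar\tau\zeta\approx c+ib$ for some constants $b,c$. So $\psi=\arg\tau$ and $\rho_-$ satisfy the three equations \eqref{eq:pendulum} with $\approx$ in place of $=$.

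If $\Lambda=1$, then $U$ has a non-degenerate maximum equal to $0$, and the third equation gives exponential convergence to the equilibrium. If $\Lambda>1$, use action-angle variables near the periodic orbit. The third equation shows that the action converges exponentially. Then so does the derivative of the angle, which therefore has an asymptotic phase.

In both cases, the data of $E$ on $v=0$ are exponentially close to those of a fixed parametrized unduloid $\U$. The $v$-equations propagate this to the whole half-cylinder. As $\U$ is congruent to a limit of $E$, the two periods in $v$ agree.

It remains to pass from the data to the immersions. The identity component $\mathcal I$ of the isometry group acts simply transitively on horizontal unit vectors. Along $v=0$, the normalized horizontal part of $e_2$ defines curves $\Psi$ and $\Psi_0$ in $\mathcal I$, for $E$ and $\U$ respectively. The curve $M=\Psi_0^{-1}\Psi_0'$ is periodic, and $\Psi^{-1}\Psi'\approx M$. We look for a curve $\eta$ in the Lie algebra such that $\Psi\exp\eta$ has logarithmic derivative $M$. This is an equation of the form
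\[
\eta'+[M,\eta]=O(e^{-\delta u})+O(|\eta|^2).
\]
For small $\delta'\in(0,\delta)$, Floquet theory gives a right inverse of the left-hand side on the functions that are $O(e^{-\delta'u})$ on $[u_0,\infty)$, bounded uniformly in $u_0$. For $u_0$ large, the contraction principle provides a solution $\eta=O(e^{-\delta'u})$.

Thus $\Psi\exp\eta=g\Psi_0$ for a fixed $g\in\mathcal I$. Integrating along the circles $u=\text{const}$, we conclude that $E$ and $g(\U)$ are exponentially close, with all derivatives.
\end{proof}

\begin{corollary}
Let $\Sigma\subset\H^2\times\R$ be a properly embedded $H$-surface of finite topology, $H>\frac12$. Then $\Sigma$ has bounded curvature and at most linear area growth. It is conformally a closed Riemann surface with finitely many punctures, and its Abresch--Rosenberg differential has a double pole at each of them.
\end{corollary}

\begin{remark}
In $\R^3$, the unduloids are also the only examples with two ends and arbitrary finite genus \cite{KKS}. Theorem \ref{thm:ends} describes the ends of such a surface in $\H^2\times\R$, but we do not prove that its genus is zero. In positive genus $Q$ has zeros, at which $S_2$ is singular, so Lemma \ref{lem:liouville} does not apply.
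\end{remark}

\end{document}
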